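\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Par}{\mathsf{P}}
\newcommand{\oV}{\overline{V}}
\newcommand{\uV}{\underline{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{On Shattering in Mean-Field Spin Glasses\\ at Every Temperature and External Field}
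\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine when the Gibbs measure of a non-quadratic Ising or spherical mixed $p$-spin model shatters, allowing an external field and any amount of replica symmetry breaking. Away from critical parameters, it splits into separated clusters smaller than its pure states if and only if an explicit map built from the Parisi measure rises above the diagonal. We deduce that shattering accompanies discontinuous transitions at every level of replica symmetry breaking, with no genericity assumption on the mixture.
\end{abstract}

\section{Introduction and main results}

In the random first-order picture of the glass transition, the Gibbs measure first breaks into exponentially many clusters, and the order parameter jumps later, when a few of them take over \cite{KT87,Mon95}. Auffinger, El Alaoui and Sellke \cite{AES25} proved a form of this prediction at zero external field. They showed that if replica symmetry breaks discontinuously at $\beta_c$ and $\beta_c^2\xi''(0)<1$, then the Franz--Parisi potential is non-monotone for $\beta$ slightly below $\beta_c$. Their proof compares the model with a planted one, which requires the quenched and annealed free energies to agree. We remove this requirement and the genericity condition, construct the clusters, and identify the region in which they exist.

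For independent standard Gaussians $g=(g_{i_1,\dots,i_k})$, let
\[
H(\sigma)=\sum_{k\ge2}\frac{\gamma_k}{N^{(k-1)/2}}\sum_{i_1,\dots,i_k\le N}g_{i_1,\dots,i_k}\sigma_{i_1}\cdots\sigma_{i_k}\,,\qquad \xi(t)=\sum_{k\ge2}\gamma_k^2t^k\,,
\]
where $0<\xi(1+\alpha)<\infty$ for some $\alpha>0$. We normalize $x\cdot y=\frac1N\sum_ix_iy_i$ and $|x|^2=x\cdot x$. Let $\mu_0$ be uniform on $\Sigma_N=\{-1,1\}^N$ or on $\Sigma_N=\{|\sigma|=1\}$. For $\beta>0$ and $h\in\R$, the Gibbs measure is
\[
\de\mu(\sigma)=Z_N^{-1}\exp\big(\beta H(\sigma)+Nh\,\one\cdot\sigma\big)\,\de\mu_0(\sigma)\,.
\]
We write $F=\lim\frac1N\E\log Z_N$, $\zeta$ for the Parisi measure, and $q_P=\max\operatorname{supp}\zeta$. The \emph{parameters} $\vartheta$ are $\beta$, $h$ and any fixed finite collection of the $\gamma_k$.

\begin{definition}
There is a \textbf{discontinuous} RSB transition at $\vartheta_c$ if
$\bar q:=\limsup_{\vartheta\to\vartheta_c}q_P(\vartheta)>q_P(\vartheta_c)$.
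\end{definition}

The case studied in \cite{AES25} is $h=0$ and $q_P(\vartheta_c)=0$. Discontinuous transitions from $r$ to $r+1$ steps of replica symmetry breaking are constructed for every $r$ in \cite{AL26}.

For an open interval $J$, let $U_J(\sigma)=\frac1N\log\mu\{\tau:\sigma\cdot\tau\in J\}$. With $\sigma\sim\mu$, the upper and lower Franz--Parisi potentials \cite{FP95} are
\[
\oV(q)=\inf_{J\ni q}\limsup_{N\to\infty}\E\,U_J(\sigma)\,,\qquad \uV(q)=\inf_{J\ni q}\liminf_{N\to\infty}\E\,U_J(\sigma)\,.
\]
In the setting of \cite{AES25} both equal $F_\beta(q)-F(\beta)$. Our notion of shattering is the geometric one of \cite{AMS25,Ala24}. \emph{Exponentially small} means at most $e^{-cN}$ for some $c>0$ and all large $N$.

\begin{definition}\label{def:sh}
The measure $\mu$ is \textbf{shattered at overlap $q$} if for some $c>0$, with exponentially high probability, there are sets $C_1,\dots,C_n\subset\Sigma_N$ such that:
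\begin{enumerate}
\item each $C_j$ lies in a ball of $\R^N$ of radius $\sqrt{1-q}$;
\item distinct sets are at distance at least $c$;
\item $\mu(\bigcup_jC_j)\ge1-e^{-cN}$;
\item $\mu(C_j)\le e^{-cN}$ for all $j$.
\end{enumerate}
\end{definition}

Pure states have radius $\sqrt{1-q_P}$, so the range of interest is $q>q_P$. Define $\Gamma$ on $[q_P,1]$ by
\[
\frac1{1-\Gamma(q)}=\frac1{1-q_P}+\beta^2\big(\xi'(q)-\xi'(q_P)\big)\quad\text{(sphere)},\qquad \Gamma(q)=\E\tanh^2(X_q)\quad\text{(Ising)},
\]
where $X$ is the diffusion attached to the Parisi formula (see Section~\ref{sec:prelim}). Set
\[
S(q)=\frac{\beta^2}2\int_{q_P}^q\xi''(t)\big(t-\Gamma(t)\big)\de t\,,\qquad q_*=\sup\big(\{q_P\}\cup\{q:\Gamma(q)>q\}\big)\,.
\]
Optimality of $\zeta$ gives $S\ge0$. We call the parameters \emph{non-critical} if $S>0$ on $(q_P,1]$.

\begin{theorem}\label{thm:main}
Suppose that $\xi$ is not quadratic and the parameters are non-critical. Let $q\in(q_P,1)$.
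\begin{enumerate}
\item[(a)] If $q<q_*$, then $\mu$ is shattered at overlap $q$. For each $\eps>0$ the clusters can be taken to have mass at most $e^{-N(S(q_*)-\eps)}$.
\item[(b)] If $q>q_*$, then for each $c>0$, with exponentially high probability, no family of sets satisfies items 1--3 of Definition~\ref{def:sh}.
\end{enumerate}
Thus $\mu$ is shattered at some overlap above $q_P$ if and only if $\Gamma(q)>q$ for some $q>q_P$.
\end{theorem}

The next result describes the potential. Its first part shows that non-criticality is the second condition in the definition of shattering used in \cite{AES25}.

\begin{theorem}\label{thm:FP}
The following hold for every mixture, temperature and field.
\begin{enumerate}
\item[(a)] $\uV(q_P)=0$. Moreover $\oV<0$ on $(q_P,1]$ if and only if the parameters are non-critical.
\item[(b)] At non-critical parameters, $\uV(q_*)\ge-S(q_*)$.
\item[(c)] If $\xi$ is convex on $[-1,1]$, or if $q_P=0$, then $\oV\le-S$ on $[q_P,1]$.
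\end{enumerate}
\end{theorem}

When (b) and (c) both apply and $q_*>q_P$, the potential has a strict local maximum at $q_*$, of height exactly $-S(q_*)$. Finally, we extend the main theorem of \cite{AES25}.

\begin{theorem}\label{thm:disc}
Suppose there is a discontinuous RSB transition at $\vartheta_c$, and let $q_P(\vartheta_c)<q<\bar q$. There are $a\in(q,\bar q)$ and a neighborhood of $\vartheta_c$ throughout which $\oV(a)<\uV(\bar q)$. If $\xi$ is not quadratic, then $\mu$ is shattered at overlap $q$ at every non-critical point of this neighborhood with $q_P<q$.

In particular, if $h=0$ and replica symmetry breaks discontinuously at $\beta_c$, then for some $\delta>0$ every $\beta\in[\beta_c-\delta,\beta_c)$ is non-critical and satisfies both conclusions.
\end{theorem}

For $h=0$ and $\beta<\beta_c$, the criterion of Theorem~\ref{thm:main} is the dynamical threshold predicted in \cite{KT87,CHS93}; on the sphere it reads $\beta^2\xi'(q)(1-q)>q$. In that regime, cluster decompositions were obtained for pure models of large degree in \cite{AMS25,GJK23,Ala24}. A weaker decomposition, carrying mass $e^{-o(N)}$, appears in \cite{BJ24}. See \cite{Kim26} for non-shattering results in the pure spherical model, and \cite{DS24,DS25} for the potential and the stationary dynamics of spherical models. We know of no earlier result of the type of Theorem~\ref{thm:main} with a field or with broken replica symmetry.

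The main idea is that planting \cite{AC08}, although it fails globally, remains valid inside each pure state. A change of the disorder of norm $O(\sqrt N)$ does not affect energy differences within such a state. This is a form of the uniform concentration principle of Subag \cite{Sub24} and Chen, Panchenko and Subag \cite{CPS23}.

\begin{remark}
The inequality $\oV(a)<\uV(\bar q)$ is the form in which non-monotonicity is proved in \cite{AES25}. In their setting it gives an interval of strict increase, since the potential is continuously differentiable on the sphere and is $\beta^2\xi$ plus a concave function on the cube.

Three questions are not settled here. We do not prove Theorem~\ref{thm:FP}(c) for non-convex $\xi$ when $q_P>0$, nor monotonicity of the potential when $q_*=q_P$, nor a matching lower bound on the cluster masses.
\end{remark}

\section{Technical Preliminaries}\label{sec:prelim}

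From now on $\beta$ is absorbed into $\xi$. We write
\[
\Delta(a,b)=\xi(a)-\xi(b)-\xi'(b)(a-b)\,,\qquad\theta(t)=t\xi'(t)-\xi(t)\,,
\]
and $o_\eta(1)$ for a quantity tending to $0$ with $\eta$, after $N\to\infty$. With probability $1-e^{-2N}$, both $H/N$ and $\nabla H$ are $O(1)$-Lipschitz on a ball of radius slightly larger than $1$; see e.g.\ \cite{HS25}.

\paragraph{The Parisi formula}
Let $p$ be uniform on $\{-1,1\}$ in the Ising case, and let $p(\de s)=(2\pi)^{-1/2}\exp\big(\frac{q_P-s^2}{2(1-q_P)}\big)\de s$ in the spherical case. Put $\varphi(x)=\log\int e^{xs}p(\de s)$. Let $\Phi^f$ solve
\begin{equation}\label{eq:pde}
\partial_t\Phi=-\tfrac12\xi''(t)\big(\partial_{xx}\Phi+z(t)(\partial_x\Phi)^2\big)
\end{equation}
on $[0,q_P]$ with $z(t)=\zeta([0,t])$ and $\Phi^f(q_P,\cdot)=f$, and set
\[
\Par(f)=\Phi^f(0,h)-\frac12\int_0^{q_P}z\,\de\theta+\frac12\Delta(1,q_P)\,.
\]
Let $\de X_t=\xi''(t)z(t)\,\partial_x\Phi^\varphi(t,X_t)\de t+\sqrt{\xi''(t)}\,\de B_t$ with $X_0=h$. In the Ising case we continue it past $q_P$ with drift $\xi''(t)\tanh X_t$. Write $X=X_{q_P}$.

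\begin{proposition}[\cite{Tal06a,Tal06b,Pan08,Pan13,Che13,AC15,Che17}]\label{prop:parisi}
We have $F=\Par(\varphi)$, $\E\varphi'(X)^2=q_P<1$ and $S\ge0$. The function $F$ is differentiable in $h$. The measure $\zeta$ is continuous in $(\xi,h)$, and so is $\Gamma(q)$ on the set where $q_P\le q$. If all $\gamma_k\ne0$, the law of the overlap under $\E\mu^{\otimes2}$ converges to $\zeta$.
\end{proposition}

On the sphere, the formula of \cite{Tal06a} involves a Lagrange multiplier. Its stationarity equation and that of $\zeta$ at $q_P$ show that it equals $\xi'(1)-\xi'(q_P)+(1-q_P)^{-1}$, which gives the form above. Since $z\le1$, Jensen's inequality at each step of the Parisi recursion yields
\begin{equation}\label{eq:jensen}
\Par(\varphi+k)\le F+\log\E e^{k(X)}\,.
\end{equation}

Given $X$, draw a spin $s$ from the law proportional to $e^{Xs}p(\de s)$; then $\E s^2=1$. For $q\ge q_P$, observe $y=t_qs+\sqrt{t_q}Z$, where $t_q=\xi'(q)-\xi'(q_P)$ and $Z\sim N(0,1)$. Let $\lambda_q$ be the law of $M_q=\E[s|X,y]$. In both models $\Gamma(q)=\E M_q^2$, and the usual identities for the Gaussian channel give
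\begin{equation}\label{eq:channel}
\Gamma'(q)=\xi''(q)\,\E\big[\operatorname{Var}(s|X,y)^2\big]\,,\qquad \mathsf I(s;y|X)=\frac12\int_{q_P}^q\xi''(t)(1-\Gamma(t))\de t\,,
\end{equation}
where $\mathsf I$ is mutual information. If $\Gamma(q)=q$, the posterior law of $s$ on the sphere is $N(M_q,1-q)$. In the Ising case $1-\Gamma(q)=e^{-t_q/2}\E[\operatorname{sech}(X)\operatorname{sech}(X+\sqrt{t_q}Z)]$. So in both models $\Gamma$ is analytic on $(q_P,1]$. As $\Gamma(1)<1$, its fixed points there are isolated.

Call $q$ \emph{admissible} if $\Gamma(q)=q$ and $S>S(q)$ on $(q,1]$. Both $q_*$ and the largest zero of $S$ are admissible, and $\Gamma'(q)\le1$ at admissible points.

\paragraph{Interpolation}
We use Guerra's method \cite{Gue03} in the form given in \cite{Pan13}. Let $z$ be a nondecreasing step function on $[0,q]$ with values in $[0,L)$. Let $(w_\alpha)$ be the Ruelle cascade with parameter $z/L$ and overlaps $Q_{\alpha\alpha'}\le Q_{\alpha\alpha}=q$. Let $Z_{\alpha,1},\dots,Z_{\alpha,N}$ and $Y_\alpha$ be independent Gaussian processes with covariances $\xi'(Q)$ and $\theta(Q)$ respectively. Then
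\begin{equation}\label{eq:rpc}
\frac1{NL}\E\log\sum_\alpha w_\alpha e^{L\sum_if(h+Z_{\alpha,i})}=\Phi(0,h)\,,\qquad\frac1{NL}\E\log\sum_\alpha w_\alpha e^{L\sqrt NY_\alpha}=\frac12\int_0^qz\,\de\theta\,,
\end{equation}
where $\Phi$ solves \eqref{eq:pde} with $\Phi(q,\cdot)=f$. General $z$ are treated by approximation.

We also use Talagrand's positivity principle \cite[Theorem 1]{Pan07}. For every $\eps>0$ there is a random perturbation of the Hamiltonian, with variance bounded in terms of $\eps$ only, under which two replicas from any measure on any Euclidean unit sphere have inner product at least $-\eps$ with probability $1-\eps$ on average. It costs $O(1)$ in the log-partition function. By adding independent perturbations, we may apply it to finitely many normalized vector-valued functions of the configuration at once.

\paragraph{Concentration of the potential}
The next lemma takes the place of contiguity with a planted model.

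\begin{lemma}\label{lem:conc}
For each $\eps>0$ there is $c>0$ such that for every $J$ meeting $[-1,1]$ and all large $N$,
\begin{equation}\label{eq:conc}
\E\mu\{\sigma:|U_J(\sigma)-\E U_J|>\eps\}\le e^{-cN}\,.
\end{equation}
The functions $\oV,\uV$ are continuous in the parameters, uniformly in $q$, and they vanish on $\operatorname{supp}\zeta$.
\end{lemma}

\begin{proof}
Given $\sigma$, the density of $g$ relative to the Gaussian measure is proportional to $e^{H(\sigma)-\log Z_N}$, which is log-concave. The conditional law therefore satisfies Gaussian concentration \cite{Led01}, and $U_J(\sigma)$ is $O(N^{-1/2})$-Lipschitz in $g$. If the Hamiltonian is changed uniformly by at most $\kappa N$, then $U_J$ moves by at most $2\kappa$ and the conditional density by a factor at most $e^{4\kappa N}$. Hence the conditional mean moves by $o_\kappa(1)$.

Since $F$ is differentiable in $h$, the magnetization $\one\cdot\sigma$ is exponentially likely to be within $\kappa$ of $\partial_hF$. Two such points are related by a symmetry of $\Sigma_N$ that moves $\one$ by $O(\sqrt\kappa)$. So their conditional means differ by $o_\kappa(1)$. As $U_J$ is bounded in $L^2$, \eqref{eq:conc} follows.

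With high probability, a small change of parameters moves the Hamiltonian by at most $\kappa N$, and the law of $(g,\sigma)$ by a factor at most $e^{2\kappa N}$. By \eqref{eq:conc} for the two models, $\E U_J$ moves by $o_\kappa(1)$, uniformly in $J$. The same holds for a small perturbation making all $\gamma_k$ nonzero. If $J$ meets $\operatorname{supp}\zeta$, then $\E e^{NU_J}$ is bounded below in such a perturbed model by Proposition~\ref{prop:parisi}. Thus $\E U_J\to0$ there by \eqref{eq:conc}, and we let the perturbation tend to zero.
\end{proof}

\section{Upper bounds by interpolation}

\begin{proposition}\label{prop:upper}
Let $q\in[q_P,1]$. If $S(q)>0$ then $\oV(q)<0$. If $\xi$ is convex on $[-1,1]$ then $\oV(q)\le-S(q)$.
\end{proposition}

\begin{proof}
Fix $J\ni q$ and $0<\delta<\eps\le1$ with $\delta$ small. Take $L=1+\eps$, $z(t)=\zeta([0,t])$ for $t<q_P$, and $z=1+\delta$ on $[q_P,q]$. Define
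\begin{gather*}
G_u(\sigma,\alpha)=\sqrt uH(\sigma)+\sqrt{uN}Y_\alpha+N(h\one+\sqrt{1-u}Z_\alpha)\cdot\sigma\,,\\
A(u)=\frac1N\E\log\sum_\alpha w_\alpha\int e^{G_u(\sigma,\alpha)}\Big(\int_{\sigma\cdot\tau\in J}e^{G_u(\tau,\alpha)}\de\mu_0(\tau)\Big)^\eps\de\mu_0(\sigma)\,.
\end{gather*}
For $\eps=1$ this is the two-replica interpolation of \cite{Tal06b}. Draw $(\alpha,\sigma)$ from the outer Gibbs measure and then $\tau,\tilde\tau$ independently from the inner one. Let primes denote an independent copy, and $Q=Q_{\alpha\alpha'}$. Gaussian integration by parts gives
\begin{gather*}
2A'(u)=L\Delta(1,q)+O(|J|^2)-\eps(1-\eps)\E\la\Delta(\tau\cdot\tilde\tau,q)\ra-\E\la\mathcal E\ra\,,\\
\mathcal E=\Delta(\sigma\cdot\sigma',Q)+\eps\Delta(\sigma\cdot\tau',Q)+\eps\Delta(\tau\cdot\sigma',Q)+\eps^2\Delta(\tau\cdot\tau',Q)\,.
\end{gather*}
If $\xi$ is convex, the last two terms of $2A'$ can be dropped.

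We claim that they can also be dropped for any $\xi$ when $\eps=1$. Let $a_1=\sigma\cdot\sigma'$ and $a_2=\tau\cdot\tau'$, and let $b_1,b_2$ be the cross overlaps. Suppose that the vectors $\sigma$, $\tau$ and $\sigma^{\otimes k}-(-\tau)^{\otimes k}$, $k\ge1$, have nonnegative inner products with their primed copies. Then $a_i\ge0$ and $(-b_1)^k+(-b_2)^k\le a_1^k+a_2^k$. Taking $k=1$ and then $k$ large and even, we see that the negative parts $(b_1^-,b_2^-)$ are weakly majorized by $(a_1,a_2)$. The function $D(x)=\Delta(x\vee Q,Q)$ is convex and nondecreasing. For $x\ge Q$ we have $\Delta(-x,Q)+\Delta(x,Q)=\xi(x)+\xi(-x)+2\theta(Q)\ge0$. For $0\le x\le Q$ we have $\Delta(-x,Q)\ge x\xi'(x)-\xi(x)\ge0$. Hence
\[
\mathcal E\ge D(a_1)+D(a_2)-D(b_1^-)-D(b_2^-)\ge0\,.
\]
By compactness, finitely many approximate sign conditions give this up to any prescribed error. The positivity principle proves the claim.

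By Jensen's inequality, $A(1)\ge LF+\eps\E U_J+\frac L2\int_0^qz\,\de\theta+o(1)$. At $u=0$ we drop the constraint. With $t=t_q$ and $\varphi_t(x)=\log\int e^{xs-ts^2/2}p(\de s)$, we have for all $y\in\R^N$
\[
\log\int e^{Ny\cdot\sigma}\de\mu_0(\sigma)\le\sum_i\varphi_t(y_i)+Nt/2+o(N)\,.
\]
(On the sphere, restrict $p^{\otimes N}$ to $1\le|\sigma|\le1+1/N$.) So \eqref{eq:rpc} gives $A(0)\le L(\Phi^{f}(0,h)+t/2)+o(1)$, where
\[
f(x)=\frac1{1+\delta}\log\E e^{(1+\delta)\varphi_t(x+\sqrt tZ)}=\varphi(x)+\delta k(x)+O\big(\delta^2(1+x^2)\big)\,.
\]
Here $k(X)$ is the relative entropy of the law of $ts+\sqrt tZ$ given $X$ with respect to $N(0,t)$. Thus $\E k(X)=\frac12\int_{q_P}^q\xi''\Gamma$ by \eqref{eq:channel}. We use the identity $t-\theta(q)+\theta(q_P)+\Delta(1,q)=\Delta(1,q_P)$, then \eqref{eq:jensen} and the Gaussian tails of $X$, to get
\[
\frac{\eps}{1+\eps}\oV(q)\le\Par(f)-F-\frac\delta2\big(\theta(q)-\theta(q_P)\big)\le-\delta S(q)+O(\delta^2)\,.
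\]
For the first assertion take $\eps=1$. For the second let $\delta\uparrow\eps$ and then $\eps\downarrow0$.
\end{proof}

Let $\varphi^*$ be the Legendre transform of $\varphi$. For $m$ in the convex hull of $\Sigma_N$, put $I(m)=\frac1N\sum_i\varphi^*(m_i)$ on the cube and $I(m)=-\frac12\log(1-|m|^2)$ on the sphere. The first expression is also valid on the sphere when $|m|^2=q_P$. The TAP free energy is
\[
T(m)=\tfrac1NH(m)+h\,\one\cdot m-I(m)+\tfrac12\Delta(1,|m|^2)\,.
\]
The next lemma is a perturbed form of the upper bound of Chen and Panchenko \cite{CP18}.

\begin{lemma}\label{lem:tap}
Let $k:\R\to[-1,1]$ be $1$-Lipschitz and $0<\delta\le1$. For small $\kappa>0$, with exponentially high probability, every $m$ with $||m|^2-q_P|\le\kappa$ satisfies
\[
T(m)+\frac\delta N\sum_ik(m_i)\le F+\delta\,\E k(M_{q_P})+O(\delta^2)\,.
\]
\end{lemma}

\begin{proof}
Let $k_0=\delta k-\varphi^*$ and $f(x)=\sup_v\{xv+k_0(v)\}$. Take $q=q_P$, $z(t)=\zeta([0,t])$ and $L=1/\kappa$, and consider
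\[
\frac1{NL}\E\log\sum_\alpha w_\alpha\int_{||m|^2-q_P|\le4\kappa}e^{L(G_u(m,\alpha)+\sum_ik_0(m_i))}\de m\,.
\]
Its derivative in $u$ is $\frac L2\E\la\Delta(|m|^2,q_P)-\Delta(m\cdot m',Q)\ra$, which is at most $O(\kappa)$ by the positivity principle. Replacing the integrals by maxima at $u=0,1$ costs $o_\kappa(1)$. By \eqref{eq:rpc}, the expected maximum of the left-hand side of the lemma is therefore at most $\Par(f)+o_\kappa(1)$. Since $\varphi''\le1$, we have $f\le\varphi+\delta\,k\circ\varphi'+\delta^2/2$. Now apply \eqref{eq:jensen} and Gaussian concentration.
\end{proof}

\section{Planting inside pure states}\label{sec:plant}

In Sections~\ref{sec:plant}--\ref{sec:converse} we assume that
\begin{equation}\label{eq:standing}
\oV<0\quad\text{on }(q_P,1]\,,
\end{equation}
which holds at non-critical parameters by Proposition~\ref{prop:upper}.

We will use countably many exponentially likely events, indexed by rational tolerances and dense families of test functions. A deterministic sequence of disorders, defined along a subsequence of $N$, is \emph{regular} if it eventually belongs to each of them. It suffices to prove Theorem~\ref{thm:main} along every regular sequence, with constants allowed to depend on the sequence. Indeed, if a conclusion failed with probability $e^{-o(N)}$, a diagonal argument would produce a regular sequence violating it. So we fix a regular sequence, and pass to subsequences freely.

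A sequence of probability measures $\nu$ on a ball of fixed radius is \emph{$\eps$-centered at $m$} if for each $\eps'>\eps$,
\[
\sup_{|w|\le1}\nu\{x:w\cdot(x-m)>\eps'\}\quad\text{is exponentially small.}
\]
Equivalently, conditioning on an event of probability $e^{-o(N)}$ always leaves the barycenter within $\eps+o(1)$ of $m$. A sufficient condition is therefore that
\begin{equation}\label{eq:pair}
\nu^{\otimes2}\{|(x-m)\cdot(x'-m)|>\eps^2\}\quad\text{is exponentially small.}
\end{equation}
We call $\nu$ \emph{pure} if it is $0$-centered at some $m$, its \emph{center}. A \emph{pure state} is a pure sequence $\rho\le e^{o(N)}\mu$.

\begin{lemma}\label{lem:purify}
Along a subsequence, any $\nu$ can be made pure by conditioning on events of probability $e^{-o(N)}$.
\end{lemma}

\begin{proof}
Among all such conditionings along subsequences, maximize the limiting norm of the barycenter $m$. The maximum is attained, by diagonalization. For a maximizer, $\{m\cdot(x-m)>\eps\}$ has probability $o(1)$ for each $\eps$, as otherwise conditioning on it would increase the norm. Since $m\cdot(x-m)$ is bounded and has mean zero, we may condition further so that it is uniformly $o(1)$. Any later conditioning then has a barycenter $m'$ with $|m'|^2=|m|^2+|m'-m|^2+o(1)$. Maximality gives $|m'-m|\to0$.
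\end{proof}

\paragraph{Bands and planted models}
For $1/\eta\in\mathbb N$, let $\cN_\eta$ be the set of points of $\eta\mathbb Z^N$ in the interior of the convex hull of $\Sigma_N$. It is an $\eta$-net of size $e^{O(N)}$. Let $\cN_\eta(q)$ consist of those points whose empirical law is within $2\eta$ of $\lambda_q$ in the distance $W_2$.

For $m\in\cN_\eta$, consider the product measure with mean $m$ on the cube, or $N(m,(1-|m|^2)I_N)$ in the spherical case, where $|m|$ will stay away from $1$. Let $y(m)=\operatorname{artanh}(m)$ or $m/(1-|m|^2)$ respectively. The \emph{band} $B(m)$ is the set on which
\[
|\sigma|^2-1\,,\qquad m\cdot(\sigma-m)\,,\qquad y(m)\cdot(\sigma-m)
\]
are at most $\sqrt\eta$ in absolute value. Let $\pi_m$ be the product measure conditioned on this exponentially likely set. Since $\eta|y(m)|\ll\sqrt\eta$, any measure on $\Sigma_N$ that is $O(\eta)$-centered at $m$ also gives $B(m)$ exponentially high probability. On $B(m)$,
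\begin{equation}\label{eq:density}
\frac1N\log\frac{\de\pi_m}{\de\mu_0}=I(m)+O(\sqrt\eta)\,.
\end{equation}
On the sphere, measures on $\Sigma_N$ are compared with $\pi_m$ after multiplication by an independent radius distributed as the norm of a standard Gaussian vector. Conversely, measures on $B(m)$ are projected radially. This changes energies by $O(\sqrt\eta N)$, and we leave it implicit.

Write $H(x)=\la g,\Psi(x)\ra$, so that $\la\Psi(x),\Psi(x')\ra=N\xi(x\cdot x')$, and let
\[
H_m(x)=H(m+x)-H(m)-N\nabla H(m)\cdot x=\la g,\Psi_m(x)\ra\,.
\]
Expanding $\xi$ gives
\begin{equation}\label{eq:cov}
\tfrac1N\la\Psi_m(x),\Psi_{m'}(x')\ra=\Delta(m\cdot m'+x\cdot x',\,m\cdot m')+O(|m\cdot x'|+|m'\cdot x|)\,.
\end{equation}
For another disorder $\hat g$, with Hamiltonian $\hat H$, put
\[
\ell_m(\sigma)=\exp\big(\hat H_m(\sigma-m)-\tfrac12\|\Psi_m(\sigma-m)\|^2\big)\,.
\]
Under the \emph{planted law} $\bbP_m$, we draw $\sigma\sim\pi_m$ and let $\hat g$ be $\Psi_m(\sigma-m)$ plus standard Gaussian noise. Its density relative to the product of $\pi_m$ and the Gaussian measure is $\ell_m(\sigma)$.

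\begin{lemma}\label{lem:transfer}
Fix in advance a family of $e^{O(N)}$ sets of disorders, each of probability at least $e^{-N}$ under the Gaussian law or a planted law. Along a regular sequence, each set contains a point $\hat g$ with the following property. If $\nu$ is $\eps$-centered at $m\in\cN_\eta$, with $\eps>0$, then outside a set of exponentially small $\nu$-mass,
\begin{equation}\label{eq:transfer}
\tfrac1N\big(H(x)-H(m)\big)+h\,\one\cdot(x-m)=\tfrac1N\hat H_m(x-m)+O(\eps)\,.
\end{equation}
If in addition $x\in B(m)$, then
\begin{equation}\label{eq:local}
\frac{\de\mu}{\de\pi_m}(x)=\ell_m(x)\exp\big\{N\big(T(m)-F+O(\eps+\sqrt\eta)\big)\big\}\,.
\end{equation}
The implicit constants do not depend on the family or on $\eta$.
\end{lemma}

\begin{proof}
Planted shifts have norm $O(\sqrt N)$ and change the Lipschitz constant of $H/N$ by $O(1)$. By Gaussian isoperimetry and a union bound, it is therefore exponentially likely that each set contains a point $\hat g$ with $\|\hat g-g\|\le L\sqrt N$ and with $\hat H/N$ being $O(1)$-Lipschitz. Only $L$ depends on the family.

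Let $D(x)$ be the left side of \eqref{eq:transfer} minus $\frac1N\hat H_m(x-m)$. It is $C$-Lipschitz, vanishes at $m$, and equals $\frac1N\la g-\hat g,\Psi(x)\ra$ plus an affine function. Suppose $\{D>2C\eps\}$ has mass $e^{-o(N)}$ along a subsequence. Condition on it, and use Lemma~\ref{lem:purify} to get a pure $\nu'$ with barycenter $m'$. Then $|m'-m|\le\eps+o(1)$. Purity gives
\[
\|\E_{\nu'}\Psi(x)-\Psi(m')\|^2=N\big(\E\xi(x\cdot x')-2\E\xi(x\cdot m')+\xi(|m'|^2)\big)=o(N)\,.
\]
So $\E_{\nu'}D=D(m')+o(1)\le C\eps+o(1)$, a contradiction. The same argument applies to $-D$. Finally, \eqref{eq:local} follows from \eqref{eq:density}--\eqref{eq:transfer} and $\frac1N\log Z_N\to F$.
\end{proof}

\begin{lemma}\label{lem:states}
The center $m$ of any pure state satisfies $T(m)\to F$, and its empirical law converges to $\lambda_{q_P}$ in $W_2$.
\end{lemma}

\begin{proof}
Let $\rho$ be a pure state, and suppose $|m|^2\to q$. For $J\ni q$ we have $U_J(\sigma)\ge-o(1)$ for $\rho$-most $\sigma$, hence on a set of $\mu$-mass $e^{-o(N)}$. By \eqref{eq:conc}, $\oV(q)=0$. So $q\le q_P$ by \eqref{eq:standing}.

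Conversely, $\uV(q_P)=0$ and \eqref{eq:conc} give $(\rho\otimes\mu)\{\sigma\cdot\tau\ge q_P-\eps\}\ge e^{-o(N)}$. Purity then gives $\mu\{m\cdot\tau\ge q_P-2\eps\}\ge e^{-o(N)}$. By Lemma~\ref{lem:purify}, some pure state has a center $m'$ with $m\cdot m'\ge q_P-2\eps$. As $|m'|^2\le q_P+o(1)$, we conclude that $q=q_P$.

For $n\in\cN_\eta$, the set $\{\int\ell_n\de\pi_n\le2\}$ has Gaussian measure at least $1/2$. Apply Lemma~\ref{lem:transfer} to these sets, with $n$ within $\eta$ of $m$. Then \eqref{eq:local} holds on a set of $\rho$-mass $1-o(1)$, hence of $\mu$-mass $e^{-o(N)}$. Integrating it over this set gives $T(n)\ge F-O(\sqrt\eta)$. Thus $T(m)\ge F-o(1)$. Both assertions now follow from Lemma~\ref{lem:tap} for $\pm k$ and $\delta\downarrow0$, together with $|m|^2\to q_P$.
\end{proof}

Let $q\ge q_P$ be a fixed point of $\Gamma$. For $|b|\le q$ and $q':=q+|a-b|\le1$, define
\[
K(a,b)=S(q')-S(q)+\Delta(q',q)-\Delta(a,b)\,.
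\]
We have $\Delta(a,b)=\int_0^{|a-b|}(|a-b|-w)\,\xi''(b\pm w)\de w$, with the sign of $a-b$, and $|b\pm w|\le q+w$. Hence
\begin{equation}\label{eq:K}
K(a,b)\ge S(q')-S(q)\,,\quad\text{strictly if $b<\min(a,q)$ and $\xi$ is not quadratic.}
\end{equation}
For a closed set $A$, let $K(A)$ be the minimum of $K(a,b)$ over all such pairs with $a\in A$.

\begin{lemma}\label{lem:RS}
Given $A$ and $\eps>0$, there is $c>0$ such that the following holds for all small $\eta$, large $N$ and $m,m'\in\cN_\eta(q)$. With $\bbP_m$-probability at least $1-e^{-cN}$,
\[
\int\one\big\{\sigma\cdot\tau\in A,\ |m\cdot(\tau-m')|\le\sqrt\eta\big\}\,\ell_{m'}(\tau)\,\de\pi_{m'}(\tau)\le e^{-N(K(A)-\eps)}\,.
\]
If $m=m'$, the minimum defining $K(A)$ may be restricted to $b=q$.
\end{lemma}

\begin{proof}
We ignore errors that can be made much smaller than $\eps$ by taking $\eta$ small and discarding an event of probability $e^{-cN}$, with $c$ independent of $\eta$. Put $x_0=\sigma-m$, $x=\tau-m'$ and $b=m\cdot m'$. The term $m'\cdot x_0$ is such an error. Cutting $A$ into short pieces, we may assume that $\sigma\cdot\tau=a$, so that $x_0\cdot x=r:=a-b$. By \eqref{eq:cov}, the planted shift contributes $N\Delta(a,b)$ to $\log\ell_{m'}$.

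Let $t=\xi'(q')-\xi'(q)$. Interpolate the noise part of $\hat H_{m'}(x)$ to $N\sqrt t\,z\cdot x$, with $z$ standard Gaussian. For $R\ge0$ we have $\Delta(q+R,q)-tR\ge\Delta(q',q)-t|r|$. By the positivity principle and Gaussian concentration, $\frac1N\log$ of the integral is therefore at most
\[
\Delta(a,b)+\frac{t|r|-\Delta(q',q)}2+\frac1N\E_z\log\int_{x_0\cdot x=r}e^{N(\sqrt tz\cdot x-t|x|^2/2)}\de\pi_{m'}\,.
\]
Add $Nt(\operatorname{sgn}(r)\,x_0\cdot x-|r|)=0$ to the exponent and drop all constraints. The last term is then at most
\[
-t|r|+\frac1N\sum_i\E_z\log L_i(y_i)\,,\qquad y=\operatorname{sgn}(r)\,tx_0+\sqrt tz\,,
\]
where each $L_i$ is a probability density relative to $N(0,t)$. Under the product measure the summands are independent and subexponential, so the sum concentrates. By Gibbs' inequality, the mean of the $i$th summand is at most the relative entropy of the law of $y_i$ with respect to $N(0,t)$. This no longer depends on $m'$. Since $m\in\cN_\eta(q)$, these entropies average to $\frac12\int_q^{q'}\xi''(w)(\Gamma(w)-q)\de w$ by \eqref{eq:channel}. Using $t|r|-\Delta(q',q)=\int_q^{q'}\xi''(w)(w-q)\de w$, the terms add up to $-K(a,b)$.
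\end{proof}

We draw two consequences for $\mu$. The first is a lower bound on the mass of a band, in the spirit of \cite{Sub24,CPS23}. The second bounds the cost of coupling two possibly different pure states.

\begin{lemma}\label{lem:band}
Let $q$ be admissible and $\eps>0$. There is $c>0$ such that for small $\eta$ and large $N$, each $v\in\cN_\eta(q)$ has a probability measure $\nu_v\le e^{N(F-T(v)+O(\eps))}\mu$ with $\nu_v\{w\cdot(\tau-v)>2\eps\}\le e^{-cN}$ for all $|w|\le1$.
\end{lemma}

\begin{proof}
Under $\bbP_v$, the posterior law of $\sigma$ is $\nu=\ell_v\pi_v/L$, where $L=\int\ell_v\de\pi_v$. Since $L$ is the density of $\hat g$, we have $\bbP_v(L<e^{-\kappa N})\le e^{-\kappa N}$ for any $\kappa>0$. Apply Lemma~\ref{lem:RS} with $m=m'=v$ and $A=\{a:|a-q|\ge\eps^2/2\}$. The exponent is positive by \eqref{eq:K} and admissibility. Given $\hat g$, the point $\sigma$ is itself a sample from $\nu$. So for small $\kappa\le\eps$, it is exponentially likely that $L\ge e^{-\kappa N}$ and that $\nu$ satisfies \eqref{eq:pair} at a fixed rate. Apply Lemma~\ref{lem:transfer} to these events, and let $\nu_v$ be $\nu$ conditioned on \eqref{eq:local}. The conclusion holds for every sequence of points $v$, hence uniformly.
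\end{proof}

\begin{lemma}\label{lem:two}
Define $K$ with $q=q_P$. Fix $A$ and $\eps>0$, and let $\eta$ be small. Let $\Pi\le e^{N(s+o(1))}\mu\otimes\mu$ be a probability measure with $\Pi\{\sigma\cdot\tau\in A\}\to1$. Suppose that its first marginal is a pure state, and that its second marginal is $2\eta$-centered at the center of a pure state. Then $s\ge K(A)-2\eps$.
\end{lemma}

\begin{proof}
Round the two centers to points $m,m'\in\cN_\eta$. By Lemma~\ref{lem:states} these lie in $\cN_\eta(q_P)$, and $T=F+o_\eta(1)$ at both. Given $\hat g$, call $\sigma$ bad if the bound of Lemma~\ref{lem:RS} fails. By Markov's inequality, $\int_{\rm bad}\ell_m\de\pi_m\le2e^{-cN}$ with Gaussian probability at least $1/2$. Take $\hat g$ from Lemma~\ref{lem:transfer} for these events. With $\Pi$-probability $1-o(1)$, \eqref{eq:local} holds for $\sigma$ at $m$ and for $\tau$ at $m'$, and $|m\cdot(\tau-m')|\le\sqrt\eta$. Within this event, bad $\sigma$ have $\Pi$-mass at most $e^{N(o_\eta(1)-c)}$, which tends to $0$. The remaining pairs with $\sigma\cdot\tau\in A$ have $\Pi$-mass at most $e^{N(s-K(A)+\eps+o_\eta(1))}$, and this mass tends to $1$.
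\end{proof}

\section{Proof of Theorem~\ref{thm:main}(a)}

We first attach a center to each typical configuration, using Bolthausen's iteration \cite{Bol14} in the planted model. The energy computation follows \cite{Sel24}.

We need the state evolution theorem \cite[Proposition 3.1]{AMS21}. Let $W$ be a Hamiltonian with mixture $\chi$, and let $z^0$ have i.i.d.\ coordinates of finite variance. For Lipschitz $f_k$ acting coordinatewise, set
\[
u^k=f_k(z^0,\dots,z^k)\,,\qquad z^{k+1}=\nabla W(u^k)-\sum_{j=1}^k\chi''(\E U^kU^{j-1})\,\E[\partial_jf_k]\,u^{j-1}\,.
\]
Then the joint empirical law of the iterates converges in $W_2$, in probability, to that of $(Z^k,U^k)_k$. Here $U^k=f_k(Z^0,\dots,Z^k)$, and $(Z^k)_{k\ge1}$ is centered Gaussian and independent of $Z^0$, with $\E Z^{j+1}Z^{k+1}=\chi'(\E U^jU^k)$.

Fix an admissible $q_1>q_P$, and put $\tilde\xi(r)=\Delta(q_P+r,q_P)$.

\begin{lemma}\label{lem:amp}
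For each $\eps>0$ there is $c>0$ such that for small $\eta$, large $N$ and $m\in\cN_\eta(q_P)$, there is a map $v(\sigma,\hat g)$ with the following property. Let $\sigma^1,\sigma^2\sim\pi_m$ be independent, and let $\hat g$ be $\Psi_m(\sigma^1-m)+\Psi_m(\sigma^2-m)$ plus Gaussian noise. With probability $1-e^{-cN}$, the points $v^j=v(\sigma^j,\hat g)$ have empirical laws within $\eps$ of $\lambda_{q_1}$, and
\[
|v^j\cdot\sigma^j-q_1|\le\eps\,,\quad|(v^1-m)\cdot(v^2-m)|\le\eps^2\,,\quad\frac{\hat H_m(v^j-m)}N\ge\int_{q_P}^{q_1}\xi''(t)(1-t)\de t-\eps\,.
\]
\end{lemma}

\begin{proof}
Let $r=q_1-q_P$, $t_1=\tilde\xi'(r)$ and $x=\sigma-m$. Consider first an idealized setting in which $W$ has mixture $\tilde\xi$ and the pairs $(m_i,\sigma_i)$ are i.i.d.\ copies of $(M_{q_P},s)$. Start from $u^0=\sqrt{r/(1-q_P)}\,x$. For $k\ge1$, let $u_i^k=f(m_i,x_i,z_i^k)$ be the posterior mean of $x_i$ given $m_i$ and the observation $t_1x_i+z_i^k$, computed as if $z_i^k\sim N(0,t_1)$.

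Since $\Gamma(q_1)=q_1$, induction gives $Z^k\sim N(0,t_1)$ for $k\ge1$. Thus $M_{q_P}+U^k$ has law $\lambda_{q_1}$ and inner product $q_1$ with $s$. Also $\E(U^k)^2=\E[U^k(s-M_{q_P})]=r$, $\E[U^k|M_{q_P}]=0$ and $\E\partial_zf=1-q_1$.

The numbers $a_k=\E U^kU^{k+1}$ satisfy $a_0\in[0,r]$ and $a_{k+1}=\psi(a_k)$. Here $\psi(a)$ is the mean product of two copies of $f$ whose Gaussian arguments have covariance $\tilde\xi'(a)$. By Hermite expansion, $\psi$ is a power series with nonnegative coefficients. Moreover $\psi(0)>0$, $\psi(r)=r$, and $\psi'(r)=\Gamma'(q_1)\le1$ by \eqref{eq:channel}. Hence $\psi(a)>a$ on $[0,r)$, and $a_k\to r$.

For $w\in[0,1]$, run one further step with input $wu^k$. Gaussian integration by parts gives
\[
u^k\cdot\nabla W(wu^k)\to(1-q_1)\big(\tilde\xi'(wa_{k-1})+wa_{k-1}\tilde\xi''(wa_{k-1})\big)\,.
\]
Integrating over $w$ shows that $W(u^k)/N\to(1-q_1)\tilde\xi'(a_{k-1})$. The planted term adds $\tilde\xi(r)$. As $k\to\infty$, the total tends to $(1-q_1)t_1+\tilde\xi(r)=\int_{q_P}^{q_1}\xi''(t)(1-t)\de t$.

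Now run the iteration for both $x^1$ and $x^2$ with the same $W$. Since $\tilde\xi'(0)=0$, induction shows that the two limiting runs are independent given $M_{q_P}$. So the iterates of each run are asymptotically orthogonal to $m$, to the other planted vector, and to the other run. Fix a large $k$ and put $v=m+u^k$.

It remains to remove the idealizations. We may approximate $f$ by a Lipschitz function and encode a fine rounding of $(m_i,x_i^1,x_i^2)$ in $z_i^0$. On an exponentially likely event, the first $k$ iterates are Lipschitz functions of these data and of the disorder. The empirical law of the data is exponentially likely to be close to the ideal one. By Gaussian concentration, the conclusions thus hold up to any fixed error with probability $1-e^{-cN}$, uniformly in small $\eta$.

Let $P$ be the projection onto $m^\perp$. Define $v(\sigma,\hat g)$ by running the iteration with $W(u)$ replaced by $\la\hat g-\Psi_m(\sigma-m),\Psi_m(Pu)\ra$. By \eqref{eq:cov}, the noise part of this function can be coupled to $W(Pu)$ with an error $o_\eta(1)$ in the gradient. At the ideal iterates, both the projection and the other planted term have a negligible effect on the gradient, by the orthogonality above and $\tilde\xi'(0)=0$. So the actual iterates stay close to the ideal ones.
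\end{proof}

\begin{proposition}\label{prop:centers}
For each $\delta>0$ there is $c>0$ such that for large $N$ there are a set $E$ with $\mu(E^c)\le e^{-cN}$, a map $v$ on $E$ with finite range, and probability measures $\nu_v$, satisfying:
\begin{enumerate}
\item[(i)] $|v(\sigma)|^2$ and $v(\sigma)\cdot\sigma$ are within $\delta$ of $q_1$;
\item[(ii)] $\nu_v\le e^{N(S(q_1)+\delta)}\mu$;
\item[(iii)] for $|w|\le1$, both $\nu_v\{w\cdot(\tau-v)>\delta\}$ and $\mu\{\sigma\in E:w\cdot(v(\sigma)-\sigma)>\delta\}$ are at most $e^{-cN}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho$ be a pure state, take $\eta\ll\eps\ll\delta$, and round the center of $\rho$ to $m\in\cN_\eta(q_P)$. Given $\hat g$, consider the pairs that violate Lemma~\ref{lem:amp} and satisfy $|(\sigma^1-m)\cdot(\sigma^2-m)|\le\sqrt\eta$. By \eqref{eq:cov} and a Gaussian change of measure, the integral of $\ell_m(\sigma^1)\ell_m(\sigma^2)$ over these pairs has mean at most $e^{N(o_\eta(1)-c)}$. We use Markov's inequality and Lemma~\ref{lem:transfer} to choose $\hat g$, and write $v(\sigma)=v(\sigma,\hat g)$. By \eqref{eq:local} and purity, the conclusions of Lemma~\ref{lem:amp} are then exponentially likely under $\rho^{\otimes2}$.

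By \eqref{eq:pair}, the law of $v(\sigma)$ is $\eps$-centered at $m$, so \eqref{eq:transfer} applies to it. Up to $o_\eps(1)$, $I(v)-I(m)$ is the mutual information in \eqref{eq:channel} at $q_1$. Also $\Delta(1,q_P)-\Delta(1,q_1)=\int_{q_P}^{q_1}\xi''(t)(1-t)\de t$. Therefore, for $\rho$-most $\sigma$,
\[
T(v)-F\ge\int_{q_P}^{q_1}\xi''(t)\Big((1-t)-\frac{1-\Gamma(t)}2-\frac{1-t}2\Big)\de t-o_\eps(1)=-S(q_1)-o_\eps(1)\,.
\]
Round $v$ to $\cN_\eps(q_1)$, and take $\nu_v$ from Lemma~\ref{lem:band} with a tolerance much smaller than $\delta$. For small $\eps$ this gives (i)--(iii), with $\rho$ in place of $\mu$ in (iii), on a set of $\rho$-mass $1-o(1)$.

It follows that for some $c>0$ and all large $N$, every set of $\mu$-mass at least $e^{-cN}$ has a subset $E'$ of positive mass on which (i)--(iii) can be arranged, with $\mu(\cdot|E')$ in (iii). Otherwise there would be counterexamples with $c\to0$. Lemma~\ref{lem:purify} would give a pure state inside them, contradicting the previous paragraph. Let $E$ be the union of a maximal disjoint family of such subsets $E'$. The bound (iii) is preserved under mixtures, and $v$ takes values in $\cN_\eps$.
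\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Take $q_1=q_*$. Choose $a_0\in(q_P,q_*)$ with $\Gamma(t)>t$ on $[a_0,q_*)$, so that $q_*$ is the unique minimizer of $S$ on $[a_0,1]$. We may assume $q>a_0$. Choose $a_0<a_1<a_2<a_3<q_*$ with $2a_2-q_*>q$. In the definition of $K$ at $q_P$, we have $q'\ge a$ for $a\ge a_0$, with equality only if $b=q_P$. So \eqref{eq:K} gives
\begin{equation}\label{eq:gap}
K([a_0,1])\ge S(q_*)\,,\qquad K([a_0,a_3])>S(q_*)\,.
\end{equation}
Apply Proposition~\ref{prop:centers} with a small $\delta$.

We claim that after an exponentially small set is removed from $E$,
\begin{equation}\label{eq:ogp}
\sigma\cdot v(\sigma')\notin[a_1,a_2]\qquad\text{for all }\sigma,\sigma'\in E\,.
\end{equation}
Since $v$ has finite range, $E$ splits into finitely many cells such that violation of \eqref{eq:ogp} depends only on the cells of $\sigma$ and $\sigma'$. Discard the null cells, and go through the violating pairs of cells $(B,B')$ in turn. Starting from $\Pi=0$, add to $\Pi$ the largest multiple of $\mu(\cdot|B)\otimes\mu(\cdot|B')$ that keeps both marginals at most $\mu$. At the end, each violating pair has a saturated cell. The saturated cells have total $\mu$-mass at most twice the mass of $\Pi$. So it suffices to show that the mass of $\Pi$ is exponentially small.

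Suppose not. Normalize $\Pi$ and apply Lemma~\ref{lem:purify} twice, so that both marginals become pure states. Given $(\sigma,\sigma')\sim\Pi$, draw $\tau\sim\nu_{v(\sigma')}$. By (ii), the law of $(\sigma,\tau)$ is at most $e^{N(S(q_*)+\delta+o(1))}\mu\otimes\mu$. By (iii), $\tau$ is $2\delta$-centered at the center of $\sigma'$, and $\sigma\cdot\tau\in[a_0,a_3]$ with probability $1-o(1)$. For small $\delta$, Lemma~\ref{lem:two} contradicts \eqref{eq:gap}. This proves the claim.

List the values of $v$ on the reduced set $E$ as $v_1,\dots,v_n$. Let $C_j$ be the set of $\sigma\in E$ for which $j$ is the first index with $\sigma\cdot v_j>a_2$. By (i), these sets cover $E$, and $|\sigma-v_j|^2\le1-2a_2+q_*+\delta\le1-q$ on $C_j$. If $\sigma\in C_j$ and $\sigma'\in C_k$ with $j<k$, then \eqref{eq:ogp} gives $\sigma'\cdot v_j<a_1$. Hence $|\sigma-\sigma'|\ge a_2-a_1$.

Finally, discard the clusters of mass above $e^{-N(S(q_*)-\eps)}$. Suppose their union had mass $e^{-o(N)}$. Draw $\sigma$ from $\mu$ conditioned on this union, and $\tau$ from $\mu$ conditioned on the cluster of $\sigma$. The radius bound gives $\E[\sigma\cdot\tau]\ge q>a_0$, so $\sigma\cdot\tau\ge a_0$ with probability bounded below. Condition on this event and make both marginals pure. Lemma~\ref{lem:two} gives $S(q_*)-\eps\ge K([a_0,1])$, contrary to \eqref{eq:gap}. So the discarded mass is exponentially small. Item 4 of Definition~\ref{def:sh} holds because $S(q_*)>0$.
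\end{proof}

\section{Proof of Theorem~\ref{thm:main}(b)}\label{sec:converse}

A cluster is a piece of information about $\sigma$ that no single spin can change. We bound such information by a cavity argument, in the spirit of the link between slow dynamics and reconstruction \cite{MS06}.

Let $x\in\R^N$ have independent centered coordinates, whose laws come from a fixed finite list of finitely supported laws. Let $\chi(r)=\sum_{k\ge2}c_k^2r^k$ be a polynomial. Let $Y$ consist of the tensors $c_kN^{-(k-1)/2}x^{\otimes k}$ plus standard Gaussian noise. Put
\[
\Lambda_i(r)=\E\Big[\E\big[x_i\,\big|\,\sqrt{\chi'(r)}\,x_i+Z\big]^2\Big]\,,\qquad\Lambda=\frac1N\sum_i\Lambda_i\,.
\]
A \emph{label} is a random variable $U$ drawn from a kernel $Q(\cdot|x,Y)$. It is \emph{stable} if
$\E\max_{x'}\|Q(\cdot|x,Y)-Q(\cdot|x',Y)\|_{\rm TV}$ is exponentially small, where $x'$ differs from $x$ in one coordinate.

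\begin{lemma}\label{lem:cavity}
Suppose $\Lambda(r)\le r-\delta$ for all $r\ge r_1$, where $r_1,\delta>0$ are fixed. Then there is no stable label $U^0$ with an estimator $\hat x(Y,U^0)$ such that $|x-\hat x|^2\le|x|^2-r_1$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
We use the pinning method \cite{Mon08}. Let $y$ consist of $\omega$, uniform on $[0,N^{-1/2}]$, and of $\sqrt\omega x$ plus fresh Gaussian noise. Given any side information, the posterior covariance satisfies $\frac{\de}{\de\omega}\E\operatorname{tr}\operatorname{Cov}=-\E\|\operatorname{Cov}\|_F^2$. Hence $\E\|\operatorname{Cov}\|_F^2=O(N^{3/2})$. So the overlap of two posterior samples concentrates at the squared norm of the posterior mean.

Let $r^\star$ be the supremum of $\limsup\E|\E[x|Y,y,U]|^2$ over stable labels, and choose $U$ within $\delta/2$ of it. Let $Y^{-i}$ be the entries of $Y$ not involving the index $i$, and let $Y^i$ be the others. Run Glauber dynamics for the law of $x_{-i}$ given $Y^{-i}$, started from $x_{-i}$. Let $U^i$ be its state after $n\le e^{c'N}$ steps, where $c'>0$ is small.

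First, $n$ can be chosen so that $U^i$ is stable. We use the entropy argument of \cite{BDKY15}. Let $P$ be the transition matrix, and let $\mathsf I_n$ be the mutual information between the states at times $0$ and $n$ given $Y^{-i}$. It is nonincreasing and $O(N)$. So for some $n\le e^{c'N}$,
\[
\E\sum_{x'}P(x_{-i},x')\,{\rm KL}\big(P^n(x',\cdot)\,\|\,P^{n+1}(x_{-i},\cdot)\big)=\mathsf I_n-\mathsf I_{n+1}=O(Ne^{-c'N})\,.
\]
Given $x$, the local log-odds are Gaussian with bounded mean and variance. So it is exponentially likely that $P(x_{-i},x')\ge e^{-c'N/4}$ for $x'=x_{-i}$ and for all its neighbors. Pinsker's inequality gives stability, uniformly in $i$.

Second, $U$ can be simulated from $(Y,U^i)$ up to $o(1)$ in total variation. To see this, replace $Y^i$ by pure noise. The likelihood ratio between the two laws is bounded in $L^2$ in both directions, so $U$ remains stable, with half the rate. Under the new law the dynamics is stationary given $(x_i,Y)$. For small $c'$, the kernel $Q$ therefore changes by $o(1)$ in total along the $n$ steps and a final resetting of $x_i$ to a fixed value. This conclusion transfers back to the original law.

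Third, let $\cF_i$ be generated by $(Y^{-i},y_{-i},U^i)$, which is independent of $x_i$, and put $r^i=|\E[x|\cF_i]|^2$. The coordinate $y_i$ and the entries in which $i$ is repeated have total signal-to-noise ratio $o(1)$. The rest of $Y^i$ is $x_i\psi(x_{-i})$ plus noise $Z$, where $\la\psi(x),\psi(x')\ra=\chi'(x\cdot x')$. Given $\cF_i$, the likelihood ratio of the value $x_i=s$ against pure noise is the posterior mean of $e^{s\la Z,\psi\ra-s^2\|\psi\|^2/2}$. Let $\bar\psi=\E[\psi|\cF_i]$, and let $\psi'$ be an independent posterior copy. Under pure noise, the squared $L^2$ distance of this ratio from $e^{s\la Z,\bar\psi\ra-s^2\|\bar\psi\|^2/2}$ is
\[
\E\big[e^{s^2\la\psi,\psi'\ra}-2e^{s^2\la\psi,\bar\psi\ra}+e^{s^2\|\bar\psi\|^2}\big]=o(1)\,,
\]
by overlap concentration. So $Y^i$ is asymptotically a scalar Gaussian observation of $x_i$ with signal-to-noise ratio $\chi'(r^i)$. Together with the second step, this gives
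\[
\E|\E[x|Y,y,U]|^2\le\frac1N\sum_i\E\big[\E[x_i|Y,y,U^i]^2\big]+o(1)=\frac1N\sum_i\E\Lambda_i(r^i)+o(1)\,.
\]

Now suppose that $U^0$ exists. The label $\bar U=(U^0,U^1,\dots,U^N)$ is stable. Let $\bar x=\E[x|Y,y,\bar U]$ and $\bar r=|\bar x|^2$. By pinning, $\bar x\cdot\E[x|\cF_i]=r^i+o(1)$ in probability, so $r^i\le\bar r+o(1)$. Also $\bar r\ge2\bar x\cdot\hat x-|\hat x|^2\ge r_1-o(1)$ in probability. Each $\Lambda_i$ is continuous and nondecreasing, and we reach the contradiction
\[
r^\star-\delta/2\le\limsup\E\Lambda(\bar r)\le\limsup\E\bar r-\delta\le r^\star-\delta\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Suppose that along a regular sequence there are sets satisfying items 1--3 with constant $c$. Take $\eta\ll\kappa\ll\eps\ll\min(c,q-q_*)$, and round the center of a pure state to $m\in\cN_\eta(q_P)$. Draw $\sigma$ from the product measure with mean $m$, and let $x=\sigma-m$. On the sphere, round the coordinates of $x$ to a fine finite symmetric set. Call $\sigma$ \emph{good} if $\sigma\in B(m)$ and the rounding error is at most $\kappa$; this is exponentially likely.

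Let $\chi$ be a truncation of $(1-\kappa)\tilde\xi$ at a high degree. We have $\Gamma(t)\le t$ on $[q_*,1]$, and lowering the signal-to-noise ratio strictly lowers $\Lambda$. So if $\eta$ and the rounding are fine enough, the hypothesis of Lemma~\ref{lem:cavity} holds with $r_1=(q+q_*)/2-q_P$.

Let $\nu_Y$ be the posterior law of $\sigma$. By \eqref{eq:cov}, we can couple $Y$ with the planted disorder $\hat g$ so that, with exponentially high probability, the log-likelihood ratio of every good $\tau$ is $\log\ell_m(\tau)+o_\kappa(1)N$. Non-criticality means that $q_P$ is admissible. As in the proof of Lemma~\ref{lem:band}, the following are then exponentially likely, with fixed rates:
\begin{itemize}
\item $\nu_Y$ gives exponentially small mass to points that are not good;
\item $\nu_Y\le e^{o_\kappa(1)N}\ell_m\pi_m$ on good points;
\item $\nu_Y$ satisfies \eqref{eq:pair}.
\end{itemize}

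Let $u(Y)$ be the infimum of the $\nu_Y$-mass left uncovered by a family satisfying items 1 and 2. We claim that $\E u(Y)$ is exponentially small. If not, then along a subsequence the three properties and $u(Y)\ge\frac12\E u(Y)$ hold together with probability at least $e^{-N}$. Lemmas~\ref{lem:transfer} and~\ref{lem:states} provide an outcome in this event for which $\nu_Y\le e^{O(\eps)N}\mu$ outside a set of exponentially small $\nu_Y$-mass. As $\eps\ll c$, the clusters of $\mu$ show that $u(Y)$ is exponentially small for this outcome, a contradiction.

For each $Y$, choose a family that attains $u(Y)$ up to $e^{-N}$. Let $U^0$ be the index of the set within distance $c/4$ of $m+x$, if there is one. It is exponentially likely that $m+x$ is within $O(\kappa)$ of one of the sets, so $U^0$ is stable. Let $m+\hat x$ be the center of the corresponding ball. Then $|x-\hat x|^2\le1-q+O(\kappa)\le|x|^2-r_1$ with probability $1-o(1)$. This contradicts Lemma~\ref{lem:cavity}.
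\end{proof}

\section{The Franz--Parisi potential and discontinuous transitions}

\begin{proof}[Proof of Theorem~\ref{thm:FP}]
Lemma~\ref{lem:conc} gives $\uV(q_P)=0$, and Proposition~\ref{prop:upper} shows that non-criticality implies \eqref{eq:standing}. Now assume only \eqref{eq:standing}, and let $q_1>q_P$ be admissible. For $\sigma\in E$ in Proposition~\ref{prop:centers}, the measure $\nu_{v(\sigma)}$ gives mass $1-o(1)$ to $\{|\sigma\cdot\tau-q_1|\le2\delta\}$. By (ii) and \eqref{eq:conc}, $\uV(q_1)\ge-S(q_1)$. Taking $q_1=q_*$ proves (b). If $S$ had a zero above $q_P$, taking $q_1$ to be the largest one would contradict \eqref{eq:standing}. This completes (a).

For convex $\xi$, part (c) is Proposition~\ref{prop:upper}. If $q_P=0$, then $h=0$ and $F=\xi(1)/2$. Events that are exponentially unlikely in the planted model are then exponentially unlikely in the original one \cite[Lemma 3.5]{AMS25}. So (c) follows from Lemma~\ref{lem:RS} with $m=m'=0$, where $K(a,0)=S(a)$ for $a\ge0$.
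\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
At every parameter, $\uV(q_P)=0$. The function $\uV$ is upper semicontinuous in $q$, and continuous in the parameters uniformly in $q$. Hence $\uV(\bar q)=0$ at $\vartheta_c$. Proposition~\ref{prop:upper} and $S\ge0$ then give $S(\bar q)=0$ there. By analyticity, some $a\in(q,\bar q)$ has $S(a)>0$ and $S'(a)<0$. Thus, at $\vartheta_c$,
\[
\oV(a)<0=\uV(\bar q)\qquad\text{and}\qquad\Gamma(a)>a\,.
\]
By Lemma~\ref{lem:conc}, $\oV(a)<\uV(\bar q)$ persists near $\vartheta_c$. By Proposition~\ref{prop:parisi}, so does $\Gamma(a)>a$ wherever $q_P<q$. At such points $q_*>q$, and Theorem~\ref{thm:main}(a) applies.

Finally, let $h=0$ and restore $\beta$. For $\beta\le\beta_c$ we have $q_P=0$, and $S(t)/\beta^2$ is strictly decreasing in $\beta$ for each $t>0$. It is nonnegative at $\beta_c$, so every $\beta<\beta_c$ is non-critical. The mixture cannot be quadratic, since then $\Gamma(a)\le\beta_c^2\xi'(a)=a$ at $\beta_c$.
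\end{proof}

\end{document}
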